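# Sparse Matrix Multiplication with Small Output: From Exponent 1/3 to 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** How much must one pay per input nonzero to multiply two sparse matrices? Abboud, Bringmann, Fischer and Künnemann [SODA 2024] showed how to pay about $m_{\rm out}^{1/3}$, where $m_{\rm out}\le m_{\rm in}$ are the numbers of nonzeros in the output and the input. Their bound does not improve even if $\omega=2$, and they proved it optimal for every output size under a hypothesis about the all-edges triangle problem.

We lower the exponent from $1/3$ to $1/4$ for polynomially small outputs. For every $\varepsilon>0$ there is a constant $C$ such that sparse matrix multiplication takes time $\widetilde O(m_{\rm in}\cdot m_{\rm out}^{1/4+\varepsilon}+m_{\rm out}^{C})$. The algorithm is deterministic for Boolean matrices and randomized for integer matrices. It refutes the hypothesis on the very instances behind the lower bound.

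The main ingredient is an algorithm that multiplies a tall sparse matrix with $z$ columns and density $z^{-\delta}$ by $x\le z$ dense vectors, at a cost of about $x^{\delta}$ per nonzero. The two classical methods pay $x$ and $z^{\delta}$. Our algorithm uses inclusion–exclusion and Reed–Muller codes, and it never calls fast matrix multiplication. We also show that going below $1/4$ is equivalent to speeding up one balanced special case.

## 1 Introduction

Let $A$ and $B$ be matrices with $m_{\rm in}$ nonzeros in total, and suppose that $AB$ has $m_{\rm out}$ nonzeros. Computing $AB$ from sparse representations is a basic task in graph algorithms, databases and computer algebra. Often the output is much smaller than the input. A database query may join two huge tables and return few rows, and a claimed matrix product may be wrong in only a few places. In this regime the known running times have the form $m_{\rm in}\cdot m_{\rm out}^{c}$, so the problem comes down to one number.

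> *What is the smallest exponent $c$ for sparse matrix multiplication with small output?*

Abboud, Bringmann, Fischer and Künnemann [ABFK24] proposed an answer. Their algorithm combines two methods, enumeration of pairs of nonzeros and dense matrix multiplication. With optimal dense multiplication it gives $c=1/3$. Their matching lower bound rests on the hypothesis that nothing beats the better of these two methods.

We give (1) an algorithm that is polynomially faster than both methods on their hard instances, (2) the resulting bound $c\le 1/4+\varepsilon$, and (3) an equivalence that identifies the new hard case.

### 1.1 Previous Work

Table 1 lists the known bounds. The heavy/light method behind the second and third rows goes back to Yuster and Zwick [YZ05].

| Source | Running time | Notes |
|---|---|---|
| van Gucht et al. [GWWZ15], Roche [Roc18] | $m_{\rm in}\cdot m_{\rm out}^{1/2}$ | randomized |
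| Amossen and Pagh [AP09], Deep et al. [DHK20] | $m_{\rm in}\cdot m_{\rm out}^{5/13}$ | Boolean |
| Abboud et al. [ABFK24] | $m_{\rm in}\cdot m_{\rm out}^{1/3}$ | unchanged if $\omega=2$ |
| **This paper** | $m_{\rm in}\cdot m_{\rm out}^{1/4+\varepsilon}$ | for $m_{\rm out}\le m_{\rm in}^{1/C(\varepsilon)}$ |

*Table 1. Bounds for $m_{\rm out}\le m_{\rm in}$, up to lower-order factors, using the current bounds for dense multiplication [Ope26, Uzn26, AvdBZ26].*

Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. For $m_{\rm out}=m_{\rm in}^r$, the algorithm of [ABFK24] takes time $m_{\rm in}^{\sigma(r)+o(1)}$, where $\sigma=\sigma(r)$ solves $\omega(\sigma-1,2-\sigma,1+r-\sigma)=\sigma$. The trivial lower bound on $\omega(\cdot,\cdot,\cdot)$ forces $\sigma(r)\ge 1+r/3$. The rectangular bounds that followed the proof of $\omega\le 9/4$ give equality for all $r\le1$ [AvdBZ26, Theorem 1.2]. So better dense algorithms cannot help in this range. Later papers derandomize the algorithm [Gra26] and make it robust [BFN26]. We know of no published bound with $c<1/3$.

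**Thin matrix products.** The closest work in technique is that of Alman and Vassilevska Williams [AV26], which refutes the 3SUM and APSP hypotheses. They preprocess an $N\times D$ matrix and a $D\times N$ matrix in truly subquadratic time, and then return any entry of the product in time $D^{q}$, for any fixed $q>0$. This needs $D\le N^{0.12}$. Majdoddin [Maj26] extends the range for thin products to $D\le N^{0.172}$. The hard instances of [ABFK24] lie outside both ranges, because one of their outer dimensions is only $D^2$.

### 1.2 Our Results

**Theorem 1.1 (Sparse Matrix Multiplication).** *For every $\varepsilon>0$ there is a constant $C=2^{O(1/\varepsilon)}$ such that sparse matrix multiplication is in time*
$$\widetilde O\big(m_{\rm in}\cdot m_{\rm out}^{1/4+\varepsilon}+m_{\rm out}^{C}\big).$$
*The algorithm is deterministic for Boolean and nonnegative integer matrices, and randomized for general integer matrices. It need not know $m_{\rm out}$.*

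For $m_{\rm out}=m_{\rm in}^r$ and small $r$, the exponent thus drops from $1+r/3$ to
$$1+\frac r4+O\!\left(\frac{r}{\log(1/r)}\right).$$

**Sparse times dense.** Theorem 1.1 rests on the following tradeoff. It concerns a tall sparse matrix $B$, that is, one whose number of rows $y$ is a large power of its number of columns $z$.

**Theorem 1.2 (Tall Sparse Matrices).** *For every $\varepsilon>0$ there is a constant $C=2^{O(1/\varepsilon)}$ with the following property. Let $x\le z$ and $\delta\in[0,1]$. Let $A\in\mathbb Z^{x\times y}$ and $Q\in\mathbb Z^{x\times z}$ be arbitrary, and let $B\in\mathbb Z^{y\times z}$ have at most $m$ nonzeros. Each of*

1. *any $m$ prescribed entries of $A^TQ$,*
2. *the product $AB$,*
3. *the product $BQ^T$*

*can be computed deterministically in time*
$$\widetilde O\Big(\big(y\,z^{1-\delta}+m\big)\cdot x^{\delta}\cdot z^{\varepsilon}+z^{C}\Big).$$

Suppose that $B$ has density $\rho=z^{-\delta}$, so that $m=yz^{1-\delta}$. Enumeration pays $x$ per nonzero. Dense multiplication pays at least $1/\rho$ per nonzero. Theorem 1.2 pays about $x^\delta$. On a logarithmic scale with base $z$, the *minimum* of $\log_z x$ and $\log_z(1/\rho)$ is replaced by their *product*.

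**All-edges triangle.** The lower bound of [ABFK24] assumes their PS-AE-Triangle hypothesis, which we recall in Section 5. It is applied to graphs whose parts have sizes $m^{\gamma}$, $m^{1-\gamma}$ and $m^{2\gamma}$, where $\gamma=r/3$. For these graphs it predicts time $m^{1+\gamma-o(1)}$. We remove almost half of the predicted gap to linear time.

**Theorem 1.3.** *For every $\varepsilon>0$ and all sufficiently small $\gamma>0$, PS-AE-Triangle$(m^{\gamma},m^{1-\gamma},m^{2\gamma},m)$ is in deterministic time $O(m^{1+(1/2+\varepsilon)\gamma})$. In particular, the PS-AE-Triangle hypothesis is false.*

**Equivalence.** The old hard case had a lopsided output and one dense input. The new one has a square output and two equally sparse inputs.

**Theorem 1.4 (The Balanced Case).** *For deterministic algorithms on nonnegative integer matrices, the following are equivalent.*

1. *For some $\eta>0$ and $C$, sparse matrix multiplication is in time $\widetilde O(m_{\rm in}\cdot m_{\rm out}^{1/4-\eta}+m_{\rm out}^C)$.*
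2. *For some $\eta'>0$ and $C'$, an $n\times y$ matrix with at most $\sqrt n$ nonzeros per column can be multiplied by a $y\times n$ matrix with at most $\sqrt n$ nonzeros per row in time $\widetilde O(y\cdot n^{1-\eta'}+n^{C'})$.*

**What we do not prove.** Our bounds are useful only when $m_{\rm out}$ is a small power of $m_{\rm in}$, and that power decays exponentially in $1/\varepsilon$. They give nothing new for $m_{\rm out}\approx m_{\rm in}$. We treat integer matrices, not arbitrary rings, and we do not claim that $1/4$ is optimal.

### 1.3 Technical Overview

By the output densification of [ABFK24], we may assume that the output is a dense $x\times z$ matrix. A heavy/light decomposition then reduces Theorem 1.1 to Theorem 1.2. The three tasks in Theorem 1.2 are transposes of one another, so we focus on the first. We must preprocess $y$ vectors (the columns of $A$) and $z$ vectors (the columns of $Q$), all of dimension $x$, so that selected inner products can be found quickly.

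**Step 1: One table for many directions.** Let $X$ be an array on the grid $[q]^u$. Suppose each of the $u$ axis directions $a$ has its own vector $Y_a$ of length $q$. We want inner products of $Y_a$ with the restrictions of $X$ to lines in direction $a$.

Put $Y(w)=\sum_a Y_a(w_a)$. Along a line in direction $a$, every summand except $Y_a$ is constant. So the sum of $X(w)Y(w)$ over the line is the desired inner product plus a single correction term. One table of $q^u$ products therefore serves all $u$ directions.

We take the $\ell$-fold tensor power of this identity, with $u^\ell\approx z$ and $q^\ell\approx x$. Lines become $\ell$-dimensional boxes, and the correction becomes an inclusion–exclusion formula with $2^\ell$ terms. We precompute partial sums over up to $(1-\delta)\ell$ directions. A query then takes about $2^\ell q^{\delta\ell}$ lookups. Making $u$ a large constant turns $2^\ell$ into $z^{\varepsilon}$. The price is a very large grid, which is why $y$ must be large.

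**Step 2: Giving each direction its own data.** Step 1 has two defects. All $u^\ell$ classes of boxes read the same array, and each class is paired with only one column of $Q$.

We give each class its own array and encode these arrays, entry by entry, with a Reed–Muller code. Then we run Step 1 once for every symbol of the code. The array of a class can be decoded along any line through its message point. We assign one such line to each column of $Q$. The code has length about $z$, the same as the number of classes, so its cost is spread over them. Each line has only $z^{\varepsilon}$ points, so each query becomes few box queries.

**Origins of the ideas.** The identity in Step 1 is a form of the constructions of Schönhage [Sch81] and Strassen [Str87]. Pruning a tensor power of such an identity, and storing partial sums for later queries, is the idea of [AV26]. An inclusion–exclusion formula is also split by degree in [ALPPW26].

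Step 2 plays the role of the separation lemma in the proof of $\omega\le9/4$ [Ope26]. That lemma uses a Fourier transform, which would spread each query over all copies. We replace it by the classical decoding of polynomials along lines [BF90, Lip91], which keeps sparse sets of queries sparse. For $\delta=0$, Theorem 1.2 recovers the known fact that sufficiently long dense products take almost linear time [Cop82, LR83].

### 1.4 Some Applications

**Join-project queries.** Joining $R(a,b)$ with $S(b,c)$ and projecting onto $(a,c)$ is a sparse Boolean product [AP09]. So this query can be answered deterministically in time $\widetilde O(N\cdot \mathrm{OUT}^{1/4+\varepsilon}+\mathrm{OUT}^C)$, where $N=|R|+|S|$.

**Error correction.** Let $A$, $B$ and $\widetilde M$ be integer matrices with $m$ nonzeros in total, and suppose that $\widetilde M$ differs from $AB$ in at most $w\geq 1$ entries. As in [Kün18, ABFK24], write
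$$AB-\widetilde M=\begin{pmatrix}A&-I\end{pmatrix}\begin{pmatrix}B\\ \widetilde M\end{pmatrix}.$$
Theorem 1.1 finds all errors in randomized time $\widetilde O(m\,w^{1/4+\varepsilon}+w^C)$. The previous bound was $m^{1+o(1)}w^{1/3}$.

**Applying a tall sparse matrix to many vectors.** Take $\delta=1-\log_z x$ in Theorem 1.2. Then $z^{1-\delta}=x$ and $x^\delta\le z^{1/4}$. So $BQ^T$ can be computed in time $\widetilde O((m+xy)\,z^{1/4+\varepsilon}+z^C)$, where $m+xy$ is the size of $B$ plus the size of the output. The better of enumeration and dense multiplication has worst-case overhead $z^{1/2}$.

### 1.5 Outline

Section 2 contains preliminaries. Section 3 proves Theorem 1.2, and Section 4 derives Theorem 1.1. Section 5 proves Theorems 1.3 and 1.4. Section 6 lists open problems.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. Randomized algorithms are Monte Carlo and succeed with high probability.

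**Machine model.** We use the word RAM with words of logarithmic size. Sparse matrices are given as lists of nonzeros, and input entries are polynomially bounded. Theorem 1.2 and Lemma 4.1 also allow entries with polylogarithmically many bits. The notation $\widetilde O$ hides factors polylogarithmic in the input size, whose exponent may depend on $\varepsilon$. Tables are stored in balanced search trees, so a lookup takes time $\widetilde O(1)$.

We use one result from earlier work on sparse matrix multiplication.

**Fact 2.1 (Output Densification [ABFK24, Section 3.2]).** *Suppose that an $x\times y$ and a $y\times z$ integer matrix with at most $m_{\rm in}$ nonzeros can be multiplied in time $T(x,y,z,m_{\rm in})$. Then sparse integer matrix multiplication is in randomized time*
$$\widetilde O\Big(\max_{x'z'\le 8m_{\rm out}}T(x',y,z',m_{\rm in})\Big),$$
*without knowledge of $m_{\rm out}$. The matrices passed to the given algorithm have entries of polylogarithmic length. For nonnegative inputs the reduction is deterministic, and the matrices it passes are nonnegative with polynomially bounded entries.*

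The next fact follows from the prime number theorem and Bertrand's postulate.

**Fact 2.2.** *There is a constant $c_0$ such that, for all $n\ge2$, the product of the primes in $(n,2n]$ is at least $2^{n/c_0}$.*

A *linear circuit* over a field is a sequence of gates. Each gate is an input variable or a linear combination $\alpha g+\beta g'$ of two earlier gates. We need the standard transposition principle; see [BLS03].

**Lemma 2.3 (Transposition).** *Given a linear circuit with $T$ gates, the coefficients of the linear form computed by its last gate can be found with $O(T)$ field operations.*

*Proof.* Maintain a formal linear combination of gates that equals the last gate. Initially it is the last gate itself. Visit the gates in reverse order and replace each non-input gate by its definition. Each replacement updates two coefficients, and at the end only input variables remain. ∎

## 3 Multiplying with a Tall Sparse Matrix

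In this section we prove Theorem 1.2. Section 3.1 carries out Step 1 of the overview, and Section 3.2 carries out Step 2. Section 3.3 passes to the integers and to the transposed problems.

### 3.1 Box Queries

Fix a prime field $\mathbb F$ and integers $1\le q\le u$, $\ell\ge1$ and $0\le d\le\ell$. Put $e=\ell-d$. We treat $u$ as a constant.

The *positions* are the pairs $(f,\pi)\in[\ell]\times[u]$. Those with first coordinate $f$ form *block* $f$.

**Definition 3.1 (Words and Boxes).** A *word* assigns to each position a symbol from $[q]\cup\{0,*\}$, such that each block contains at most one of the *special* symbols $0$ and $*$.

- The *level* of a word is its number of special symbols.
- A *point* is a word of level $0$. The set of all $q^{u\ell}$ points is $\Omega$.
- A *box* is a word with a star in every block. Its *class* is the tuple $a\in[u]^\ell$ for which the stars are at the positions $(f,a_f)$.

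For a box $\sigma$ and $i\in[q]^\ell$, let $\sigma(i)$ be the point obtained by writing $i_f$ over the star in block $f$, for every $f$.

For each class $a$, every point equals $\sigma(i)$ for exactly one box $\sigma$ of class $a$ and one $i$. The total number of boxes is
$$R=u^\ell q^{(u-1)\ell}.$$

Suppose we are given an array $X:\Omega\to\mathbb F$ and a family $Y$ of vectors $Y_a:[q]^\ell\to\mathbb F$, one for each class $a$. The *box query* for a box $\sigma$ of class $a$ asks for
$$\langle X,Y\rangle_\sigma=\sum_{i\in[q]^\ell}X(\sigma(i))\,Y_a(i).$$

We answer box queries using three tables. For a word $w$ without stars, define the following.

- $\widehat X(w)$ is the sum of $X$ over all points obtained from $w$ by replacing each $0$ with a symbol from $[q]$.
- $\widehat Y(w)=\sum_{a\in[u]^\ell}Y_a[w]$. Here $Y_a[w]=Y_a(w_{1,a_1},\dots,w_{\ell,a_\ell})$ if none of these $\ell$ symbols is $0$, and $Y_a[w]=0$ otherwise.
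- $P(w)=\widehat X(w)\,\widehat Y(w)$.

For a word $w$ with stars, let $P(w)$ be the sum of $P$ over all words obtained by replacing each star with a symbol from $[q]$. For a box $\sigma$ and a set $S\subseteq[\ell]$, let $\sigma_S$ be the word obtained from $\sigma$ by turning the stars of the blocks in $S$ into zeros.

**Lemma 3.2 (Inclusion–Exclusion).** *For every box $\sigma$,*
$$\langle X,Y\rangle_\sigma=\sum_{S\subseteq[\ell]}(-1)^{|S|}P(\sigma_S).$$

*Proof.* Let $a$ be the class of $\sigma$. Write $\sigma_S(i)$ for the point $\sigma(i)$ with the positions $(f,a_f)$, $f\in S$, overwritten by $0$. Then
$$P(\sigma_S)=\sum_{i\in[q]^\ell}X(\sigma(i))\,\widehat Y(\sigma_S(i)).$$
The sum over the coordinates $i_f$ with $f\notin S$ comes from the stars of $\sigma_S$. The sum over those with $f\in S$ comes from the definition of $\widehat X$.

It therefore suffices to show that $\sum_S(-1)^{|S|}\widehat Y(\sigma_S(i))=Y_a(i)$ for every $i$. Consider the contribution $\sum_S(-1)^{|S|}Y_{a'}[\sigma_S(i)]$ of one class $a'$.

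- If $a'=a$, then $Y_a[\sigma_S(i)]=0$ for every nonempty $S$. The contribution is $Y_a(i)$.
- If $a'\ne a$, choose $f$ with $a'_f\ne a_f$. The value $Y_{a'}[w]$ does not depend on the symbol at position $(f,a_f)$. So for each $S$ not containing $f$, the terms for $S$ and $S\cup\{f\}$ cancel. The contribution is $0$. ∎

**Lemma 3.3 (Box Queries).** *Suppose that $\widehat Y$ has been tabulated on all words without stars. After preprocessing $X$ in time*
$$\widetilde O\big(3^\ell\, q^{u\ell}\,(u/q)^{e}\big),$$
*any box query can be answered in time $\widetilde O(2^\ell q^d)$.*

*Proof. Preprocessing.* We tabulate $P$ on all words of level at most $e$, and $\widehat X$ on all such words without stars. There are $\binom{\ell}{\lambda}(2u)^\lambda q^{u\ell-\lambda}$ words of level $\lambda$. Since $q\le u$, the number of words of level at most $e$ is at most
$$q^{u\ell}(u/q)^e\sum_{\lambda}\binom\ell\lambda2^\lambda=3^\ell q^{u\ell}(u/q)^e.$$

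We fill the tables in order of increasing level. On points, $\widehat X=X$. If $w$ has a zero and no star, then $\widehat X(w)$ is the sum of the $q$ values obtained by replacing that zero. If $w$ has no star, then $P(w)$ takes one multiplication. If $w$ has a star, then $P(w)$ is the sum of the $q$ values obtained by replacing that star. Each entry thus takes $O(1)$ operations and lookups.

*Query.* By Lemma 3.2, it suffices to compute each $P(\sigma_S)$ with $O(q^d)$ operations and lookups. The word $\sigma_S$ has $|S|$ zeros and $\ell-|S|$ stars.

- Suppose $|S|\le e$. Then $\sigma_S$ has at least $d$ stars. Replace $d$ of them in all $q^d$ ways. The resulting words have level $e$, and we add up their stored values of $P$.
- Suppose $|S|>e$. Replace all stars, which gives $q^{\ell-|S|}$ words $w$ of level $|S|$. For each of them, compute $\widehat X(w)$ by replacing $|S|-e$ of its zeros in all ways and adding up $q^{|S|-e}$ stored values. Multiply by $\widehat Y(w)$, and sum over $w$. The total cost is $O(q^{\ell-|S|}q^{|S|-e})=O(q^d)$. ∎

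### 3.2 From Box Queries to Inner Products

We first record the two properties of Reed–Muller codes that we need. Let $b,s\ge2$ be integers, and let $p>bs$ be prime. Put $G=\{0,\dots,s-1\}^b\subseteq\mathbb F_p^b$. For $g\in G$, let $\chi_g$ be the polynomial of degree less than $s$ in each of its $b$ variables that equals $1$ at $g$ and $0$ on $G\setminus\{g\}$.

**Lemma 3.4 (Encoding and Local Decoding).** *Given values $c_g\in\mathbb F_p$ for $g\in G$, put $F=\sum_g c_g\chi_g$.*

1. *All values $F(v)$, $v\in\mathbb F_p^b$, can be computed from the $c_g$ by a linear circuit with $O(b\,s\,p^b)$ gates.*
2. *For all $g\in G$ and $h\in\mathbb F_p^b$, we have $c_g=-\sum_{t\in\mathbb F_p\setminus\{0\}}F(g+th)$.*

*Proof.* For the first claim, extend the table one coordinate at a time, from $s$ values to $p$ values, by univariate Lagrange interpolation. Each of the $b$ rounds produces at most $p^b$ values, and each value is a combination of $s$ earlier ones.

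For the second claim, the polynomial $t\mapsto F(g+th)$ has degree at most $b(s-1)\le p-2$. Since $\sum_{t\in\mathbb F_p}t^n=0$ for $0\le n\le p-2$, its values sum to zero. Its value at $t=0$ is $c_g$. ∎

**Parameters.** Fix a constant integer $b\ge4$. Let $1\le x\le z$ with $z\ge2$, and let $\delta\in[0,1]$. Set
$$u=2^b,\qquad \ell=\lceil\log_u z\rceil,\qquad s=2^\ell,\qquad q=\lceil x^{1/\ell}\rceil,\qquad d=\lceil\delta\ell\rceil,\qquad e=\ell-d.$$
The number of classes is $u^\ell=s^b$, and it lies in $[z,uz)$. Hence $s=O(z^{1/b})$. Moreover $q\le u$ and $x\le q^\ell\le 2^\ell x=sx$. It follows that
$$u^eq^d=u^\ell(q/u)^d\le (u^\ell)^{1-\delta}(q^\ell)^{\delta}=O(s\,z^{1-\delta}x^\delta),\qquad q^d\le q\,(q^{\ell})^{\delta}=O(s\,x^\delta). \tag{1}$$

**Lemma 3.5 (Inner Products Modulo a Prime).** *Let $p$ be a prime with $bs<p\le\widetilde O(s)$. Matrices $A\in\mathbb F_p^{x\times y}$ and $Q\in\mathbb F_p^{x\times z}$ can be preprocessed deterministically in time*
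$$\widetilde O\big(y\,z^{1-\delta}x^\delta z^{4/b}+z^{u+3}\big),$$
*after which any entry of $A^TQ$ can be computed in time $\widetilde O(x^\delta z^{4/b})$.*

*Proof.* Pad $A$ and $Q$ with zero rows, so that their rows are indexed by $i\in[q]^\ell$. Split the columns of $A$ into $\lceil y/R\rceil$ *tiles* of $R$ columns each, padding the last tile with zero columns. Within each tile, identify the columns with the $R$ boxes.

Fix a bijection $a\mapsto g_a$ from the classes to $G$. Also fix distinct vectors $h_1,\dots,h_z\in\mathbb F_p^b$, which is possible because $p^b\ge s^b\ge z$.

For a given tile and a class $a$, define the array $X_a:\Omega\to\mathbb F_p$ by
$$X_a(\sigma(i))=A[i,\sigma]\qquad\text{for all boxes $\sigma$ of class $a$ and all $i\in[q]^\ell$.}$$
For $t\in\mathbb F_p\setminus\{0\}$ and $v\in\mathbb F_p^b$, define the family $Y^{t,v}$ by
$$Y^{t,v}_a(i)=\begin{cases}Q[i,j]&\text{if }v=g_a+th_j\text{ for some }j\in[z],\\ 0&\text{otherwise.}\end{cases}$$
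There is at most one such $j$, because $t\ne0$. These families do not depend on the tile. The data structure is Algorithm 1.

---

**Algorithm 1.** Selected entries of $A^TQ$ over $\mathbb F_p$.

*Preprocessing.*

1. For every pair $(t,v)$, tabulate $\widehat Y^{t,v}$ on all words without stars.
2. For every tile:
   - (a) Compute the arrays $X^v=\sum_a\chi_{g_a}(v)X_a$ for all $v\in\mathbb F_p^b$, by applying Lemma 3.4 at each point of $\Omega$.
   - (b) For every pair $(t,v)$, run the preprocessing of Lemma 3.3 on $X^v$ and $Y^{t,v}$.

*Query $(k,j)$.*

3. Find the tile containing column $k$ of $A$, the corresponding box $\sigma$, and its class $a$.
4. For each $t\neq0$, put $v_t=g_a+th_j$ and compute $\langle X^{v_t},Y^{t,v_t}\rangle_\sigma$ by Lemma 3.3.
5. Return the negative of the sum of these $p-1$ values.

---

*Correctness.* For every $t\ne0$, the vector $Y_a^{t,v_t}$ is column $j$ of $Q$. So the returned value is
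$$\sum_{i}\Big(-\sum_{t\ne0}X^{g_a+th_j}(\sigma(i))\Big)\,Q[i,j].$$
By Lemma 3.4, the expression in parentheses equals $X_a(\sigma(i))=A[i,k]$. The returned value is therefore $(A^TQ)[k,j]$.

*Running time.* Since $b$ is constant, $p^b=\widetilde O(u^\ell)$. So there are $\widetilde O(s\,u^\ell)$ pairs $(t,v)$.

The number of words without stars is $(q^u+uq^{u-1})^\ell\le s\,u^{u\ell}=O(s\,z^u)$. Each value of $\widehat Y^{t,v}$ is a sum of $u^\ell=O(z)$ terms. Hence line 1 takes time $\widetilde O(s^2z^{u+2})\le\widetilde O(z^{u+3})$.

For one tile, line 2(a) takes time $\widetilde O(q^{u\ell}s\,u^\ell)$. This is dominated by line 2(b), which takes time
$$\widetilde O\big(s\,u^\ell\cdot3^\ell q^{u\ell}(u/q)^e\big)=\widetilde O\big(R\cdot s\,3^\ell\cdot u^eq^d\big)\le\widetilde O\big(R\cdot s^4z^{1-\delta}x^\delta\big).$$
Here we used $R=u^\ell q^{u\ell-\ell}$, the bound $3^\ell\le s^2$, and (1).

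The tiles contain at most $y+R$ columns in total, and $R\le u^{u\ell}=O(z^u)$. Also $s^4=O(z^{4/b})$, and $z^{4/b}z^{1-\delta}x^\delta\le z^2$. So line 2 takes total time $\widetilde O(y\,z^{1-\delta}x^\delta z^{4/b}+z^{u+2})$.

Finally, a query takes time $\widetilde O(p\,2^\ell q^d)=\widetilde O(s^3x^\delta)$ by (1). ∎

### 3.3 Proof of Theorem 1.2

The case $z=1$ is trivial. Otherwise put $b=\max\{4,\lceil4/\varepsilon\rceil\}$ and $C=2^b+3$. Let $T$ be the running time claimed in the theorem.

**Reduction to small primes.** Let $U$ bound the absolute values of the input entries. Every number we want to compute has absolute value at most $V=(x+y+z)U^2$. Put $p_0=bs+\lceil c_0\log(4V)\rceil$, which is $\widetilde O(s)$. By Fact 2.2, the primes in $(p_0,2p_0]$ have product greater than $2V$. Select $O(\log V)$ of them whose product still exceeds $2V$. By Chinese remaindering, it suffices to solve each task modulo each selected prime $p$. This costs a polylogarithmic factor.

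**Task 1.** Apply Lemma 3.5 and make $m$ queries. This takes time $\widetilde O(T)$.

**Task 2.** Consider the quantity
$$\Phi=\sum_{k,j}B[k,j]\cdot(A^TQ)[k,j]=\sum_{i,k,j}A[i,k]\,B[k,j]\,Q[i,j].$$
Algorithm 1 computes $\Phi$ in time $\widetilde O(T)$, using one query for each nonzero of $B$.

The sequence of operations and table addresses in this computation does not depend on the entries of $A$ and $Q$. Every table entry is linear in $A$ (the tables $X^v$ and $\widehat X$), linear in $Q$ (the tables $\widehat Y$), or bilinear (the tables $P$). Apart from multiplications by fixed constants and by entries of $B$, the only products have the form $\widehat X(w)\widehat Y(w)$.

Now treat the entries of $Q$ as variables, and run the algorithm with the given $A$ and $B$. Record each operation on a value that depends on $Q$ as a gate, and store the name of the gate in place of the value. In time $\widetilde O(T)$, this yields a linear circuit in the entries of $Q$ that computes $\Phi$. The coefficient of $Q[i,j]$ in $\Phi$ is $(AB)[i,j]$. So Lemma 2.3 gives $AB$ in time $\widetilde O(T)$.

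**Task 3.** Use the same argument with the entries of $A$ as the variables. The coefficient of $A[i,k]$ in $\Phi$ is $(BQ^T)[k,i]$. ∎

## 4 The Complete Algorithm

We first treat the case where both inputs are sparse and the output is stored densely. Then we apply output densification.

### 4.1 Input-Sparse Matrix Multiplication

**Lemma 4.1.** *Let $\varepsilon$ and $C$ be as in Theorem 1.2. Let $A\in\mathbb Z^{x\times y}$ and $B\in\mathbb Z^{y\times z}$ have at most $m$ nonzeros in total. Suppose $N=xz\ge2$, and write $x=N^{\alpha}$. Then $AB$ can be computed deterministically in time*
$$\widetilde O\big(m\,N^{\alpha(1-\alpha)+\varepsilon}+N^C\big)\le\widetilde O\big(m\,N^{1/4+\varepsilon}+N^C\big).$$

*Proof.* Transposing the product exchanges $\alpha$ and $1-\alpha$, so assume $x\le z$. Put $\delta=1-\alpha$ and $\Delta=N^{\alpha(1-\alpha)}$. Since $z=N^{1-\alpha}$, we have
$$x^\delta=z^{1-\delta}=\Delta.$$

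Call an index $k\in[y]$ *light* if row $k$ of $B$ has at most $\Delta$ nonzeros, and *heavy* otherwise. We compute the contributions of the two kinds of indices separately and add them in a dense $x\times z$ array.

For light indices, multiply each nonzero $A[i,k]$ by all nonzeros in row $k$ of $B$. This takes time $\widetilde O(m\Delta)$.

There are $y'\le m/\Delta$ heavy indices. Write the corresponding columns of $A$ as a dense matrix, which takes time $O(xy')\le O(\Delta^2y')$. Then apply Task 2 of Theorem 1.2. This takes time
$$\widetilde O\big((y'\Delta+m)\,\Delta\,z^\varepsilon+z^C\big)\le\widetilde O\big(m\Delta N^\varepsilon+N^C\big).$$
The second bound in the statement follows from $\alpha(1-\alpha)\le1/4$. ∎

For comparison, the classical heavy/light algorithm has exponent $\min\{\alpha,(1-\alpha)/2\}$ for $\alpha\le1/2$, even with optimal dense multiplication. That expression peaks at $\alpha=1/3$, with value $1/3$. Our exponent $\alpha(1-\alpha)$ equals $2/9$ there, and it is strictly smaller than the classical one for all $0<\alpha<1/2$.

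### 4.2 Sparse Matrix Multiplication

*Proof of Theorem 1.1.* Use Lemma 4.1 as the algorithm in Fact 2.1. Every call has $x'z'\le8m_{\rm out}$, and calls with $x'z'=1$ take linear time. So the total time is $\widetilde O(m_{\rm in}m_{\rm out}^{1/4+\varepsilon}+m_{\rm out}^C)$, where $m_{\rm out}$ is read as $1$ if the product is zero.

The only randomness is in Fact 2.1, and none is used for nonnegative inputs. A Boolean product has the same support as the integer product of the corresponding $0/1$ matrices, so the Boolean case follows. ∎

## 5 Relation to All-Edges Triangle

We recall the problem and hypothesis of [ABFK24]. An instance of PS-AE-Triangle$(x,y,z,m)$ is a tripartite graph with parts $X,Y,Z$ of sizes at most $x,y,z$, and with at most $m$ edges between $Y$ and $Z$. The task is to decide, for each edge between $X$ and $Z$, whether it lies in a triangle.

**Hypothesis 5.1 (PS-AE-Triangle [ABFK24]).** *For all $a,b,c\ge0$ and $\eta>0$, no algorithm solves PS-AE-Triangle$(m^a,m^b,m^c,m)$ in time $O(m^{\min\{1+a,\ \omega(a,b,c)\}-\eta})$.*

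*Proof of Theorem 1.3.* Let $C$ be the constant of Theorem 1.2 for $\varepsilon/3$, and let $0<\gamma\le1/(2C)$. Let $A$ be the biadjacency matrix between $X$ and $Y$, and $B$ the one between $Y$ and $Z$. An edge $(i,j)\in X\times Z$ lies in a triangle exactly when $(AB)[i,j]>0$.

We compute $AB$ by Theorem 1.2 with $x=m^\gamma$, $y=m^{1-\gamma}$, $z=m^{2\gamma}$ and $\delta=1/2$. Then $yz^{1/2}=m$ and $z^C\le m$. So the time is
$$\widetilde O\big(m\cdot m^{\gamma/2}\cdot m^{2\gamma\varepsilon/3}\big)\le O\big(m^{1+(1/2+\varepsilon)\gamma}\big).$$

On the other hand, a dense $y\times z$ matrix has $m^{1+\gamma}$ entries, so $\omega(\gamma,1-\gamma,2\gamma)\ge1+\gamma$. The minimum in Hypothesis 5.1 therefore equals $1+\gamma$, and any $\varepsilon<1/2$ refutes the hypothesis. ∎

### 5.1 Equivalence with the Balanced Case

*Proof of Theorem 1.4. (1) implies (2).* We may assume $\eta\le1/4$. An instance of (2) has $m_{\rm in}\le2y\sqrt n$ and $m_{\rm out}\le n^2$. So (1) solves it in time $\widetilde O(y\,n^{1-2\eta}+n^{2C})$.

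*(2) implies (1).* We may assume $\eta'\le1$. Put $\theta=\eta'/14$ and $\varepsilon=\theta^2/2$. Consider an $x\times y$ matrix $A$ and a $y\times z$ matrix $B$ with at most $m$ nonzeros, where $x\le z$, and put $N=xz$. By Fact 2.1, it suffices to multiply them in time
$$\widetilde O\big(m\,N^{1/4-\theta^2/2}+N^{O(1)}\big).$$

If $x\le N^{1/2-\theta}$, then $\alpha(1-\alpha)\le1/4-\theta^2$ in Lemma 4.1, and we are done. So assume that $N^{1/2}\le z\le N^{1/2+\theta}$. Let $a_k$ be the number of nonzeros in column $k$ of $A$, and $b_k$ the number in row $k$ of $B$. We split the indices $k$ into three groups.

- *Indices with $\min\{a_k,b_k\}\le N^{1/4-\theta}$.* Enumerating all pairs of nonzeros takes time $\widetilde O(mN^{1/4-\theta})$.

- *Other indices with $\max\{a_k,b_k\}\ge N^{1/4+2\theta}$.* There are at most $mN^{-1/4-2\theta}$ of them. Theorem 1.2 with $\delta=0$ handles them in time $\widetilde O(mN^{1/4-\theta+\varepsilon}+N^{O(1)})$.

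- *The remaining indices.* There are at most $mN^{-1/4+\theta}$ of them. Put $n=z$, so that $\sqrt n\ge N^{1/4}$. Write column $k$ of $A$ as a sum of $O(N^{2\theta})$ columns with at most $\sqrt n$ nonzeros each, and split row $k$ of $B$ in the same way. Replace $k$ by one new index for each pair of pieces. After padding with zeros, this is an instance of (2) with inner dimension $\Theta(mN^{-1/4+5\theta})$. It is solved in time
$$\widetilde O\big(mN^{-1/4+5\theta}\cdot N^{1/2+\theta-\eta'/2}+N^{O(1)}\big)=\widetilde O\big(mN^{1/4-\theta}+N^{O(1)}\big).$$

All three bounds are within the required time. ∎

## 6 Conclusions and Open Problems

Enumeration and dense multiplication together do not determine the complexity of sparse matrix multiplication. For small outputs, they miss the best exponent of $m_{\rm out}$ by at least $1/12$. We close with three questions.

**Below 1/4?** Our algorithm exploits the sparsity of only one factor, because the Reed–Muller encoding makes the other factor dense. By Theorem 1.4, further progress has to handle the case where both factors are equally sparse.

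**Larger outputs.** The constant $C$ is exponential in $1/\varepsilon$, because the grid needs a separate axis for each direction in each block. Is there a construction with $C$ polynomial in $1/\varepsilon$? More ambitiously, can the exponent $1/4$ be reached for all $m_{\rm out}\le m_{\rm in}$? This would give time $m^{5/4+\varepsilon}$ in the fully sparse setting $m=m_{\rm in}+m_{\rm out}$.

**Arbitrary rings.** Section 3.1 uses only ring operations. Section 3.2 needs lines in a small finite field, and we reach the integers by Chinese remaindering. Does Theorem 1.2 hold over every ring?
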